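\documentclass[12pt]{article}
\usepackage{amsmath, amssymb}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\Af}{\mathbb A}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Qb}{\overline{\mathbb Q}_\ell}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cZ}{{\mathcal Z}}
\DeclareMathOperator{\MW}{MW}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\cores}{cor}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
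\newtheorem{defin}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{prbm}{Problem}[section]
\newcommand{\proof}{\noindent{\textsl{Proof}.}\hskip 3pt}
\newcommand{\proofend}{\hfill $\Box$\par\smallskip}

\begin{document}

\title{\bf Dihedral covers of the plane, the Mordell-Weil groups of Artin-Schreier fibrations and cyclic division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p$ be an odd prime and let $K=\overline{\FF}_p(x,y)$. We prove that every central division algebra over $K$ of degree prime to $2p$ is cyclic. In particular, the cyclicity problem has an affirmative answer over $K$ in every prime degree other than $p$. A given Brauer class is split by a cover $T_n(v)=f(x,y)$, where $T_n$ is a Chebyshev polynomial and $f$ is additive in $y$ up to a constant term. The divisors needed for the splitting come from Heegner points over function fields, so no case of the Tate conjecture is assumed.
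\end{abstract}

\section*{Introduction}

Let $K$ be a field containing a primitive $n$-th root of unity $\zeta$. For $a,b\in K^*$, the \emph{symbol algebra} of degree $n$ is the central simple $K$-algebra with generators $X,Y$ and relations $X^n=a$, $Y^n=b$, $XY=\zeta YX$. We write $(a,b)$ for its class in the Brauer group $\Br(K)$.

\begin{defin}{\rm
\begin{enumerate}
\item[(i)] A class of the form $(a,b)$ is called a \emph{symbol of degree $n$}.
\item[(ii)] A central division algebra of degree $n$ over $K$ is called \emph{cyclic} if it contains a cyclic Galois extension of $K$ of degree $n$.
\end{enumerate}}
\end{defin}

\begin{rem}{\rm
Since $\zeta\in K$, a division algebra of degree $n$ is cyclic if and only if its class is a symbol of degree $n$.}
\end{rem}

Two questions meet in this article:
\begin{enumerate}
\item[(I)] whether division algebras over function fields of surfaces are cyclic;
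\item[(II)] how to produce divisors on dihedral covers of a surface.
\end{enumerate}

Question (I) is part of the classical problem of whether every division algebra of prime degree is cyclic, which heads the list \cite{abgv}. Here is what is known in low degree, and for surfaces in general.

\begin{prop}
\begin{enumerate}
\item[(i)] {\rm (Wedderburn; Belmans and Van den Bergh \cite{bvdb})} Over any field, division algebras of degree $3$ and of degree $5$ are cyclic.
\item[(ii)] {\rm (de Jong \cite{dj})} Over the function field of a surface over an algebraically closed field, the index of a Brauer class of period prime to the characteristic equals its period.
\end{enumerate}
\end{prop}

There are also results for algebras with a special ramification curve, such as a singular plane cubic \cite{ford}. On the arithmetic side, all division algebras over a global field are cyclic by the theorem of Albert, Brauer, Hasse and Noether. Saltman \cite{saltman} proved cyclicity in prime degree different from $p$ over function fields of $p$-adic curves. The geometric counterpart is the following problem.

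\begin{prbm}\label{pbm}{\rm
Let $K$ be the function field of a surface over an algebraically closed field $k$, for instance $K=k(x,y)$. Is every central division algebra over $K$ cyclic?}
\end{prbm}

To our knowledge, the literature contains no answer in any prime degree $\ge 7$ for any such $K$. The weaker question of whether these algebras are crossed products is a case of \cite[Problem 2.3]{abgv}.

We treat Problem~\ref{pbm} in the following setting. From now on, \textbf{$p$ is an odd prime, $k=\overline{\FF}_p$, and $n$ is prime to $2p$}.

Let $T_n$ be the polynomial with $T_n(w+w^{-1})=w^n+w^{-n}$. An \emph{affine polynomial} over a field of characteristic $p$ is a polynomial of the form
\[
f(y)=c+l_0y+l_1y^p+\cdots+l_ry^{p^r}.
\]
It is \emph{additive} if $c=0$, and it is separable if $l_0\neq0$. For a separable affine polynomial $f$ over $k(x)$, let $Z_f$ be a smooth projective model of the surface
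\[
T_n(v)=f(x,y)
\]
on which $x$ defines a morphism to $\PP^1$. This surface has two structures.
\begin{itemize}
\item It is generically of degree $n$ over the $(x,y)$-plane, and the Galois closure $w^n+w^{-n}=f$ is a dihedral cover.
\item The generic fiber $C_f$ of $x:Z_f\to\PP^1$ is geometrically a composite of Artin-Schreier covers of the $v$-line. We write $J_f$ for its Jacobian.
\end{itemize}

Our main result says that these surfaces suffice to split Brauer classes.

\begin{thm}\label{thm:split}
Let $K$ be a rational function field in two variables over $k$. Let $n$ be a power of a prime $\ell\nmid 2p$, and let $\alpha\in\Br(K)$ satisfy $n\alpha=0$. Then there are generators $x,y$ of $K$ and a separable affine polynomial $f\in k(x)[y]$ such that $\alpha$ vanishes in $\Br(k(Z_f))$.
\end{thm}

Rowen and Saltman \cite{rs} showed that dihedral algebras of odd degree are cyclic in the presence of roots of unity. Combining this with Theorem~\ref{thm:split} gives:

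\begin{thm}\label{thm:cyclic}
Let $p$ be an odd prime and let $n$ be prime to $2p$. Every element of $\Br(\overline{\FF}_p(x,y))$ killed by $n$ is a symbol of degree $n$. Hence every central division algebra over $\overline{\FF}_p(x,y)$ of degree prime to $2p$ is cyclic.
\end{thm}

\begin{cor}\label{cor:prime}
For $p$ odd, every central division algebra over $\overline{\FF}_p(x,y)$ of prime degree different from $p$ is cyclic.
\end{cor}

There is no restriction on the ramification of the algebra. We do not settle Problem~\ref{pbm} for the remaining degrees, for non-rational surfaces, or for other ground fields such as $\CC$.

The proof goes through question (II). Suppose that $\alpha$ becomes unramified on $Z_f$. It then vanishes if a certain open subset of $H^2(Z_f,\QQ_\ell(1))$ meets $\NS(Z_f)\otimes\QQ_\ell$. Over a finite field, an orthogonal summand of $H^2$ of odd dimension must contain a Tate class. If the monodromy is large, this class can be steered into the open set by varying $f$. The special shape of $f$ is what makes the class algebraic: $J_f$ is built from abelian varieties of ${\rm GL}_2$-type, and Qiu's Gross-Zagier formula \cite{qiu} applies.

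Several of these ideas have antecedents. Splitting a Brauer class by moving a cover until it acquires a divisor is Benoist's approach to the period-index problem \cite{benoist}, where the divisor comes from the density of Noether-Lefschetz loci. Rank growth forced by signs in dihedral extensions is studied by Mazur and Rubin \cite{mr}. Pries and Ulmer \cite{pu} use additive polynomials to construct surfaces satisfying the Tate conjecture. We compute monodromy by Katz's method of moments \cite{katz-mmp}.

The article has five sections. Section 1 collects the tools. In \S 2 we study the Mordell-Weil group of $J_f$, and in \S 3 we construct a family of polynomials $f$ adapted to $\alpha$. Theorems~\ref{thm:split} and~\ref{thm:cyclic} are proved in \S 4 and \S 5.

\section{Preliminaries}

We fix a prime $\ell\nmid 2p$ and an isomorphism $\Qb\cong\CC$. Cohomology of a variety is taken after extension to an algebraic closure, unless we say otherwise.

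\subsection{Summary on Brauer classes and dihedral covers}

Let $S$ be a smooth surface over an algebraically closed field $\kappa\supset k$, and let $\alpha\in\Br(\kappa(S))$ be killed by $n$. Along each irreducible curve $D\subset S$, the class $\alpha$ has a residue in $\kappa(D)^*/\kappa(D)^{*n}$. We use the following standard facts (see \cite{am}).

\begin{enumerate}
\item[(B1)] If all residues vanish, then $\alpha\in\Br(S)$. This group is zero when $S$ is projective and rational.
\item[(B2)] Let $u_1,u_2$ be local coordinates at $P\in S$, and suppose that near $P$ the class $\alpha$ is ramified at most along $u_1u_2=0$. Over the fraction field of the henselization $\cO^h_{S,P}$, it is a multiple of $(u_1,u_2)$. It is zero there if it is ramified at most along $u_1=0$.
\end{enumerate}

The next lemma is due to Rowen and Saltman \cite{rs}. We recall a proof by corestriction, in the manner of Mammone and Tignol \cite{mt}.

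\begin{lem}\label{lem:rs}
Let $K\supset k$ be a field and let $f\in K$. Suppose that $K[v]/(T_n(v)-f)$ is a field which splits $\alpha\in\Br(K)$. Then $\alpha$ is a symbol of degree $n$.
\end{lem}

\proof
Let $a$ be a root of $a^2-fa+1$ and put $K_1=K(a)$. The field $K_1(a^{1/n})$ contains a root of $T_n(v)-f$, so it splits $\alpha$. Hence $\alpha_{K_1}=(a,b)$ for some $b\in K_1^*$.

We may assume $K_1\ne K$. Then $2\alpha=\cores(a,b)$, and the norm of $a$ is $1$. If $b\in K$ or $b\in Ka$, the projection formula gives $\cores(a,b)=0$. Otherwise $b=b_1(1-b_2a)$ with $b_1,b_2\in K^*$. The Steinberg relation gives
\[
(a,b)=(a,b_1)-(b_2,1-b_2a),
\]
so $2\alpha=-(b_2,N_{K_1/K}(1-b_2a))$. Since $n\alpha=0$ and $n$ is odd, $\alpha$ is a multiple of $2\alpha$, hence a symbol.
\proofend

\subsection{A review on Mordell-Weil groups and Heegner points}

Let $F$ be a global function field of characteristic $p$. For an abelian variety $A$ over $F$, put $V(A)=T_\ell A\otimes\Qb(-1)$. If $A$ is the Jacobian of a curve, this is the first cohomology of the curve. The Kummer map embeds $A(F)\otimes\Qb$ in the Galois cohomology group $H^1(F,V(A)(1))$.

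For a Galois submodule $W\subset V(A)$, put
\[
\MW(F,W)=H^1(F,W(1))\cap\bigl(A(F)\otimes\Qb\bigr).
\]
By Zarhin's theorem \cite{zarhin}, $V(A)$ is semisimple, and every equivariant map $V(A)\to V(A')$ is a linear combination of homomorphisms $A\to A'$. Hence $\MW(F,W)$ depends only on the Galois module $W$, and it is additive in $W$. For a finite separable extension $E/F$, Weil restriction gives $\MW(F,\Ind_E^FW)=\MW(E,W)$.

\begin{thm}[Qiu]\label{thm:qiu}
Let $E/F$ be a separable quadratic extension. Let $\sigma$ be a two-dimensional $\Qb$-representation of the Galois group of $F$ which is unramified almost everywhere, is irreducible over $E$, and has determinant $\Qb(-1)$. Let $\Omega$ be a Galois character of $E$ of finite order whose Hecke character is trivial on the id\`eles of $F$. If $L(s,\sigma_E\otimes\Omega)$ has a simple zero at $s=1$, then
\[
\MW(E,\sigma_E\otimes\Omega)\neq0.
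\]
\end{thm}

This is the non-vanishing statement contained in \cite[Theorems 1.2.1 and 1.3.2]{qiu}, written in Galois terms. The translation is as follows.

The representation $\sigma$ corresponds to a cuspidal representation $\pi$ of ${\rm GL}_2$ with trivial central character. The sign of the functional equation is $-1$, so an odd number of places have local sign $-1$. By the theorem of Tunnell and Saito, these places do not split in $E$, the representation $\pi$ transfers to the incoherent quaternion algebra ramified exactly there, and the local toric periods are non-zero.

Take one of these places as the place $\infty$ of \cite{qiu}, where arbitrary level at $\infty$ is allowed. Then $\pi$ cuts out a factor $A$ of the Jacobian of a modular curve, with $\sigma\subset V(A)$. The height pairing of the $\Omega$- and $\Omega^{-1}$-components of suitable CM points on $A$ and its dual is a non-zero multiple of $L'(1,\sigma_E\otimes\Omega)$. So both components are non-zero.

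\subsection{Summary on monodromy}

We need three results.

\begin{enumerate}
\item[(M1)] (Deligne \cite{deligne}) Let $\mathcal F$ be lisse and pure of weight $0$ on a smooth geometrically connected variety over $\FF_q$. Its geometric monodromy group has semisimple identity component. The dimension of its geometric invariants is the upper limit, over the finite extensions $\FF$ of $\FF_q$, of the absolute value of the mean Frobenius trace on $\FF$-points.
\item[(M2)] (Guralnick and Tiep \cite[Theorem 1.4]{gt}) Let $G\subset O(W)$ be a closed subgroup with reductive identity component, where $\dim W\ge9$. If $\dim(W^{\otimes8})^G=105$, which is the value for $O(W)$, then $G\supset SO(W)$.
\item[(M3)] (a consequence of \cite[Theorem 3.2]{dl}) If a lisse sheaf $\mathcal F$ on a $k$-variety $U$ has finite monodromy of order prime to $p$, then $e_c(U,\mathcal F)=\operatorname{rank}\mathcal F\cdot e_c(U)$. Here $e_c$ is the Euler characteristic with compact support.
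\end{enumerate}

The following lemma takes the place of the density of Noether-Lefschetz loci.

\begin{lem}\label{lem:density}
Let $H$ be a non-degenerate quadratic space over $\QQ_\ell$, and let $\Gamma\subset\Gamma'$ be compact subgroups of $O(H)$. Assume that
\begin{itemize}
\item $H\otimes\Qb$ is an orthogonal sum of $\Gamma'$-stable subspaces $H_1,\dots,H_j$ of odd dimension $\ge3$, and
\item the identity component $G$ of the Zariski closure of $\Gamma$ becomes $\prod_i SO(H_i)$ over $\Qb$.
\end{itemize}
Let $U\subset H$ be a non-empty open set. Then $\Gamma'$ has a non-empty open subset of elements which fix a vector of $U$ and have $1$ as a simple eigenvalue on every $H_i$.
\end{lem}

\proof
Since $G$ is semisimple, $\Gamma\cap G(\QQ_\ell)$ is open in $G(\QQ_\ell)$. Choose $u\in U$ whose components $u_i\in H_i$ are all non-isotropic. The stabilizer $G_u$ is defined over $\QQ_\ell$ and becomes $\prod_iSO(u_i^\perp)$ over $\Qb$. It is connected, so $\Gamma\cap G_u(\QQ_\ell)$ is Zariski dense in it. Each $u_i^\perp$ has even dimension, so some $g\in\Gamma\cap G_u(\QQ_\ell)$ has no eigenvalue $1$ on any $u_i^\perp$.

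Let $g'\in\Gamma'$ be close to $g$. It has determinant $1$ on each $H_i$, so it has the eigenvalue $1$ there. By continuity this eigenvalue is simple. The characteristic polynomial of $g'$ on $H$ is therefore $(T-1)^jP(T)$ with $P(1)\ne0$. The vector $P(g')u/P(1)$ is fixed by $g'$, and it tends to $u$ as $g'$ tends to $g$.
\proofend

\section{The Mordell-Weil group of $J_f$}

In \S\S 2--4, $n>1$ is a power of $\ell$ and all ground fields contain $\mu_n$. We fix a non-trivial character $\psi$ of $\FF_p$. Let $\Xi$ be a set of representatives of the non-trivial characters of $\mu_n$ modulo inversion. We write $\cL_\psi$ and $\cL_\chi$ for the Artin-Schreier and Kummer sheaves.

For $\chi\in\Xi$, let $\cE_\chi$ be the direct image of $\cL_\chi$ under $\Gm\to\Af^1$, $a\mapsto s=a+a^{-1}$. Outside $s=\pm2$ it is lisse, and is given by an irreducible orthogonal representation of dimension $2$ of the dihedral group of order $2n$. Its stalks at $s=\pm2$ have dimension $1$. We have
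\[
T_{n*}\Qb=\Qb\oplus\bigoplus_{\chi\in\Xi}\cE_\chi .
\]

Let $f$ be a separable affine polynomial of degree $p^r>1$ over a field $F$, with constant term $c$. The curve $T_n(v)=f(y)$ is \'etale over the $v$-line. Since $n$ and $p^r$ are coprime, it is geometrically irreducible and has one point at infinity, which is $F$-rational. For its smooth completion $C_f$ we obtain
\begin{equation}\label{eq:dec}
H^1(C_f,\Qb)=\bigoplus_{\chi\in\Xi}V_{f,\chi},\qquad V_{f,\chi}=H^1_c(\Af^1,f^*\cE_\chi).
\end{equation}
Each $V_{f,\chi}$ is also the cohomology of the middle extension of $f^*\cE_\chi$ to $\PP^1$. As $\cE_\chi$ is orthogonal, $V_{f,\chi}$ carries a perfect alternating pairing with values in $\Qb(-1)$.

Write $\chi=\xi^2$ with $\xi$ a character of $\mu_n$. Let $\Kl_\chi$ be the Kloosterman sheaf on $\Gm$ whose stalk at $z$ is
\[
H^1_c\bigl(\{t_1t_2=z\},\ \cL_\xi(t_1/t_2)\otimes\cL_\psi(t_1+t_2)\bigr).
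\]
By \cite[Theorem 4.1.1 and \S 7.4]{katz-gkm}, it is lisse of rank $2$ with determinant $\Qb(-1)$. Inertia at $0$ acts through $\xi\oplus\xi^{-1}$, and inertia at $\infty$ acts irreducibly. In particular both act through finite groups.

\begin{lem}\label{lem:fourier}
There is a finite Galois stable subgroup $M_f\subset F^{\rm sep}$ of order $p^r$ such that
\[
V_{f,\chi}\cong\bigoplus_\lambda\Ind_{F(\lambda)}^F\bigl(\Kl_\chi(\lambda^2)\otimes\cL_\psi(-\lambda c)\bigr),
\]
where $\lambda$ runs over representatives of the Galois orbits in $M_f\setminus\{0\}$.
\end{lem}

\proof
The roots of $f-c$ form an $\FF_p$-vector space of dimension $r$. Each linear form on this space is the restriction of a unique additive polynomial $u\in F^{\rm sep}[y]$ of degree $<p^r$. The polynomial $u^p-u$ vanishes on the roots of $f-c$, so
\[
u^p-u=\lambda(f-c)
\]
for some $\lambda\in F^{\rm sep}$. The map $u\mapsto\lambda$ is additive, injective and Galois equivariant. Let $M_f$ be its image.

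The displayed identity shows that, over $F(\lambda)$, the sheaf $\cL_\psi(\lambda(s-c))$ is a summand of $f_*\Qb$. These $p^r$ summands are distinct, so they exhaust $f_*\Qb$. By the projection formula, the summand indexed by $\lambda$ contributes
\[
H^1_c\bigl(\Gm,\ \cL_\chi(a)\otimes\cL_\psi(\lambda a+\lambda a^{-1})\bigr)\otimes\cL_\psi(-\lambda c)
\]
to $V_{f,\chi}$. This vanishes for $\lambda=0$. For $\lambda\ne0$, the substitution $t_1=\lambda a$, $t_2=\lambda a^{-1}$ identifies the first factor with $\Kl_\chi(\lambda^2)$.
\proofend

\begin{cor}\label{cor:even}
Let $F=k(x)$. At every place of $F$, the inertia invariants of $V_{f,\chi}$ have even dimension.
\end{cor}

\proof
By Lemma~\ref{lem:fourier}, inertia acts through a finite group. The alternating pairing is therefore non-degenerate on the invariants.
\proofend

\begin{prop}\label{prop:heegner}
Let $F$ be a global function field. If $V_{f,\chi}$ is irreducible and $L(s,V_{f,\chi})$ has a simple zero at $s=1$, then $\MW(F,V_{f,\chi})\ne0$.
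\end{prop}

\proof
By irreducibility, $M_f\setminus\{0\}$ is a single Galois orbit. Pick $\lambda$ in it, and put $E=F(\lambda)$ and $F'=F(\lambda^2)$. Since $-\lambda$ is conjugate to $\lambda$, the extension $E/F'$ is quadratic.

The representation $\sigma=\Kl_\chi(\lambda^2)$ is defined over $F'$. Put $\Omega=\cL_\psi(-\lambda c)$. Then $V_{f,\chi}=\Ind_E^F(\sigma_E\otimes\Omega)$, so $\sigma_E$ is irreducible. Conjugation of $E/F'$ inverts $\Omega$, so $\Omega^2$ is trivial on the id\`eles of $F'$. The same holds for $\Omega$, because $\Omega^p=1$ and $p$ is odd. Theorem~\ref{thm:qiu} for $E/F'$ now gives the assertion.
\proofend

\section{A family of covers adapted to a Brauer class}

Let $K$ and $\alpha$ be as in Theorem~\ref{thm:split}. We may assume $\alpha\ne0$. By blowing up $\PP^2$, we obtain a smooth projective model $S$ of $K$ on which the ramification divisor $D$ of $\alpha$ has simple normal crossings. By (B1), $D\ne\emptyset$. Let $\Sigma$ be the set of nodes of $D$.

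\begin{lem}\label{lem:coord}
There are generators $x,y$ of $K$ with the following properties.
\begin{enumerate}
\item[(i)] The generic points of $D$ are the points of $\Af^1_{k(x)}$ defined by a separable polynomial in $y$. Its roots $\theta_1,\dots,\theta_m$ are linearly independent over $\FF_p$.
\item[(ii)] The function $x$ is injective on $\Sigma$. At each $P\in\Sigma$, the functions $t=x-x(P)$ and $y-y(P)$ are local coordinates, and $t$ is a uniformizer on both branches of $D$.
\item[(iii)] At each $P\in\Sigma$, the $\theta_i$ are $t$-adically integral. Apart from the two which correspond to the branches at $P$, they have distinct reductions. The $m-1$ distinct reductions are linearly independent over $\FF_p$.
\end{enumerate}
\end{lem}

\proof
Every finite subset of $S$ has a neighborhood isomorphic to an open subset of $\Af^2$. Indeed, induction on the number of blow-ups reduces this to the blow-up of $\PP^2$ at one point. There, the complement of a general fiber and a general line is $\Af^2$.

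Apply this to $\Sigma$ together with one point of each component of $D$, and let $D'\subset\Af^2$ be the closure of the image of $D$. After a general linear change, $D'$ is finite and generically \'etale over the $y$-line, and $y$ is \'etale on the branches at $\Sigma$.

Next add to $x$ a general polynomial in $y$ of large degree. Then $D'$ is finite and generically \'etale over the $x$-line, and $x$ is \'etale on the branches at $\Sigma$. For $P\in\Sigma$, the line $x=x(P)$ avoids any prescribed finite set of points other than $P$. Tangency of this line to $D'$ at a given smooth point with $y\ne y(P)$ and $dy|_{D'}\ne0$ imposes two conditions on the polynomial. So the line meets $D'\setminus\{P\}$ transversally, at smooth points.

It remains to obtain linear independence. If $b_1,\dots,b_j$ are distinct, then $1/(b_1-e),\dots,1/(b_j-e)$ are linearly independent over $\FF_p$ for all but finitely many $e\in k$. We therefore replace $y$ by $1/(y-e)$ for a general $e$.
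\proofend

Let $R$ be the product of the function fields of the components of $D$. It is an \'etale $k(x)$-algebra of degree $m$. Let $\rho\in R^*/R^{*n}$ be the residue of $\alpha$. For $a\in R^*$, let $a_i$ be its conjugate corresponding to $\theta_i$, and put $s_i=a_i+a_i^{-1}$.

\begin{lem}\label{lem:data}
There are $a\in R^*$ and $c\in k(x)$ satisfying the following conditions.
\begin{enumerate}
\item[(i)] On each component of $D$, the function $a$ is not an $\ell$-th power, and $\rho$ is a power of $a$ modulo $n$-th powers.
\item[(ii)] Let $P\in\Sigma$, and number the roots so that $\theta_1,\theta_2$ are the branches at $P$. Then, $t$-adically, $|s_1|>\max(1,|c|,|s_2|,\dots,|s_m|)$.
\item[(iii)] Let $(\gamma_0,\dots,\gamma_m)\in\FF_p^{m+1}$ have $\gamma_0\ne0$, or have at least two non-zero entries. Then $\gamma_0c+\sum\gamma_is_i$ has a simple pole at some place of $k(x,\theta_1,\dots,\theta_m)$.
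\end{enumerate}
\end{lem}

\proof
On each component, a representative of $\rho$ is non-constant. Extracting $\ell$-th roots as long as possible gives an $a$ satisfying (i). Multiplying $a$ by an $n$-th power preserves (i), so we can impose (ii) and (iii) by weak approximation.

For (ii), give $a$ a pole of high order on the first branch, and keep the other valuations over $x(P)$ bounded.

For each vector in (iii), choose a new point of the $x$-line over which $R$ is unramified and $a$ is a unit. Let $t$ be a parameter there. The $a_i$ can approximate arbitrary non-zero $n$-th powers in $k((t))$. Hence each $s_i$ can be kept integral, or be made to approximate any series with a pole of order $n$.
\begin{itemize}
\item If $\gamma_0\ne0$, take $c$ close to $t^{-1}$ and all $s_i$ integral.
\item If $\gamma_0=0$ and $\gamma_i\gamma_j\ne0$, take $s_i$ close to $\gamma_jt^{-n}+t^{-1}$, take $s_j$ close to $-\gamma_it^{-n}$, and keep the others integral.
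\end{itemize}
In both cases the combination has a simple pole.
\proofend

By (i) and (iii), every non-trivial $\FF_p$-linear combination of $c,s_1,\dots,s_m$ is non-constant.

Let $\Lambda\in k(x)[y]$ be the monic additive polynomial of degree $p^m$ whose roots are the $\FF_p$-linear combinations of the $\theta_i$. The Moore determinant $\det(\theta_i^{p^{j-1}})$ is non-zero. So there is a unique affine polynomial $f_0\in k(x)[y]$ of degree at most $p^{m-1}$ with
\[
f_0(0)=c,\qquad f_0(\theta_i)=s_i .
\]
We consider the affine polynomials
\begin{equation}\label{eq:family}
f=f_0+h_0\Lambda+h_1\Lambda^p,
\end{equation}
where $h_0,h_1$ are functions of $x$. For $\gamma\in\FF_p$ and a root $b=\sum\gamma_i\theta_i$ of $\Lambda$, they satisfy
\begin{equation}\label{eq:shift}
f(\gamma y+b)-\gamma f(y)=f_0(b)-\gamma c=\Bigl(1-\gamma-\sum\gamma_i\Bigr)c+\sum\gamma_is_i .
\end{equation}

\begin{prop}\label{prop:unram}
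Let $\kappa\supset k$ be algebraically closed. Let $h_0,h_1\in\kappa(x)$ be regular at the points of $x(\Sigma)$, and suppose that $f$ is separable. Then $\alpha$ is unramified at every divisorial valuation of $\kappa(Z_f)$.
\end{prop}

\proof
Since $n$ is odd, it suffices to prove this over $M=\kappa(x,y,w)$ with $w^n+w^{-n}=f$, which has degree at most $2$ over $\kappa(Z_f)$. Let $\nu$ be a divisorial valuation of $M$, and consider its center on $S_\kappa$.

If the center is a curve not in $D$, there is nothing to prove. If it is a component of $D$, then $w^n$ reduces to $a^{\pm1}$, so $\rho$ becomes an $n$-th power. If it is a closed point outside $\Sigma$, then $\alpha$ vanishes over the henselization of $M$ at $\nu$, by (B2).

Suppose now that the center is $P\in\Sigma$. We use the notation of Lemma~\ref{lem:data} (ii), and write $f=c+\sum l_jy^{p^j}$.

\medskip
\textbf{Claim.} $|l_j|\le|l_0|$ for all $j$.
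\medskip

\textsl{Proof of Claim.} Let $l$ be a coefficient of $f_0-c$ of largest absolute value. Since $|\theta_1-\theta_2|<1$, we have
\[
|s_1|=|s_1-s_2|=|f_0(\theta_1)-f_0(\theta_2)|<|l|.
\]
Hence $|l|>1$, and $|s_i-c|<|l|$ for all $i$. The reduction of $(f_0-c)/l$ is thus a non-zero additive polynomial of degree at most $p^{m-1}$ which vanishes at the reductions of all $\theta_i$. By Lemma~\ref{lem:coord} (iii) it has $p^{m-1}$ distinct roots, so its linear coefficient is non-zero. The polynomial $h_0\Lambda+h_1\Lambda^p$ has integral coefficients, so $(f-c)/l$ has the same reduction. This proves the claim.

\medskip
Let $E$ be the henselization of $\kappa(x)$ at $t=0$. It contains $\theta_i$ and $a_i$ for $i=1,2$. Put $u_i=y-\theta_i\in\cO^h_{S_\kappa,P}$. Then $u_1-u_2$ is $t$ times a unit. By the claim, $f-s_i$ is $l_0u_i$ times a unit. Units of this ring are $n$-th powers. So (B2) and the Steinberg relation give, over its fraction field,
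\[
\alpha=e\,(u_1,u_2)=e\,(t,u_2/u_1)=e\Bigl(t,\frac{f-s_2}{f-s_1}\Bigr)
\]
for some integer $e$. Taking residues along $u_i=0$, we see that $t^e$ is a power of $a_i$ modulo $E^{*n}$.

The last symbol is defined over the rational function field $E(w)$. Its only possible residues on $\PP^1_E$ lie over $f=s_1$ and $f=s_2$, and they are powers of $t^e$. At those points $w^n=a_i^{\pm1}$, so the residues vanish. Since $\Br(\PP^1_E)=\Br(E)=0$, the symbol is zero. Hence $\alpha$ vanishes over the henselization of $M$ at $\nu$.
\proofend

We next impose congruence conditions on $h_0,h_1$ which will control a parity. Call $z\in\PP^1(k)$ \emph{good} if the coefficients of $f_0$ and $\Lambda$ are regular at $z$, the polynomial $\Lambda(z,y)$ is separable, and
\begin{equation}\label{eq:good}
f_0(z,b)-\gamma c(z)\notin\FF_p
\quad\mbox{whenever }\Lambda(z,b)=0,\ \gamma\in\FF_p,\ (b,\gamma)\ne(0,1).
\end{equation}
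By (\ref{eq:shift}), all but finitely many points are good. The points of $x(\Sigma)$ are not good. After a M\"obius change of $x$, we may assume that $0$ and $\infty$ are good. Let $X\subset\Af^1$ be the set of good points other than $0$ and $\infty$.

For a point $z$ with local parameter $t$, let $\nu_z(f)$ be the number of irreducible factors of $f^2-4$ over $k((t))$. By Krasner's lemma, it is a locally constant function of $(h_0,h_1)\in k((t))^2$ on the open set where $f$ is separable of degree $p^{m+1}$.

\begin{lem}\label{lem:knob}
On the part of this open set lying in $k[[x]]^2$, the function $\nu_0$ takes both even and odd values.
\end{lem}

\proof
For general $h_0(0),h_1(0)$, the polynomial $f(0,y)$ is separable of degree $p^{m+1}$. Then $\nu_0(f)=2p^{m+1}$.

Now choose $h_0(0)$ so that $l_0(0)=0$, and choose $h_1(0)\ne0$ so that $l_1(0)\ne0$. Then $f(0,y)^2-4$ has $2p^m$ distinct roots $y_j$, each of multiplicity $p$. Put $\Lambda_j=\Lambda(0,y_j)$. By (\ref{eq:shift}) and (\ref{eq:good}), we have $\Lambda_j\ne0$, and $\Lambda_i/\Lambda_j\notin\FF_p$ for $i\ne j$.

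The coefficient of $x$ in $f(x,y_j)$ has the form
\[
A_j+h_0'(0)\Lambda_j+h_1'(0)\Lambda_j^p,\qquad A_j\in k.
\]
These expressions define pairwise non-parallel lines in the $(h_0'(0),h_1'(0))$-plane. None is parallel to the line $l_0'(0)=0$, on which $h'_0(0)$ is constant. Take a general point of the first line.

For $j\ne1$, the factor of $f^2-4$ centered at $y_j$ is Eisenstein of degree $p$. The factor centered at $y_1$ has constant term of order at least $2$ and linear term of order $1$. By its Newton polygon, it has two irreducible factors, of degrees $1$ and $p-1$. Hence $\nu_0(f)=2p^m+1$.
\proofend

By Lemma~\ref{lem:knob} and the Chinese remainder theorem, there are polynomials $h_0^*,h_1^*,\Delta\in k[x]$ such that $\Delta$ has zero set $\Af^1\setminus X$, $\deg h_i^*<\deg\Delta$, and the following holds: whenever $h_i\equiv h_i^*\bmod\Delta$, the polynomial $f$ is separable of degree $p^{m+1}$ and
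\begin{equation}\label{eq:odd}
\sum_{z\in\Af^1\setminus X}\nu_z(f)\equiv1\bmod2 .
\end{equation}
Our parameter space is
\[
\cP=\{h=(h_0,h_1)\mid h_i=h_i^*+\Delta g_i,\ \deg g_i\le d\}\cong\Af^{2d+2},
\]
where $d$ is a large integer. We write $f_h$ for the corresponding polynomial (\ref{eq:family}). We fix a finite field $\FF_q\supset\mu_n$ over which all the data are defined.

\section{Proof of Theorem~\ref{thm:split}}

We begin with some character sums. Let $\FF$ be an extension of $\FF_q$ with $Q$ elements. Implied constants below are independent of $\FF$. The trace function of $\cE_\chi$ is
\[
\varepsilon_\chi(s)=\sum_{a\in\FF^*,\ a+a^{-1}=s}\chi\bigl(a^{(Q-1)/n}\bigr).
\]
It is real and has sum zero.

For $z\in X(\FF)$ and $r=(r_0,r_1)\in\FF^2$, let $f_{z,r}$ be the specialization of $f_0+r_0\Lambda+r_1\Lambda^p$ at $x=z$. Write
\[
\sum_{y\in\FF}\varepsilon_\chi(f_{z,r}(y))=g'_\chi(z)+g_\chi(z,r),
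\]
where $g'_\chi$ collects the terms with $\Lambda(z,y)=0$.

\begin{lem}\label{lem:sums}
\begin{enumerate}
\item[(i)] The cohomology $H^*_c(\Af^1,f_{z,r}^*\cE_\chi)$ is concentrated in degree $1$ and has even dimension. Moreover $g_\chi(z,r)=O(Q^{1/2})$.
\item[(ii)] $g'_\chi(z)=O(1)$ and $\sum_{z\in X(\FF)}g'_\chi(z)=O(Q^{1/2})$.
\item[(iii)] For fixed $z$ and uniformly distributed $r$, the mean of $g_\chi$ is $0$, and the mean of $g_\chi g_{\chi'}$ is $\delta_{\chi\chi'}Q+O(Q^{1/2})$.
\end{enumerate}
\end{lem}

\proof
(i) By (\ref{eq:good}), $f_{z,r}$ is non-constant, so its degree is a power of $p$. The curve $T_n(v)=f_{z,r}(y)$ is then geometrically irreducible, which gives the vanishing of $H_c^2$. Let $j$ be the number of geometric points in a fiber of $f_{z,r}$. By (M3), $\dim H^1_c=2j-2$. The estimate is Weil's bound.

(ii) By Weil's bound, it suffices to show that $f_0^*\cE_\chi$ has no geometric invariants on any component of the curve $\Lambda=0$. Let $b$ be a root of $\Lambda$.

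If $b=\theta_i$, the sheaf is $\cL_\chi(a_i)\oplus\cL_{\chi^{-1}}(a_i)$, and Lemma~\ref{lem:data} (i) applies. Otherwise, $f_0(b)$ has a simple pole at some place, by (\ref{eq:shift}) and Lemma~\ref{lem:data} (iii). Inertia at that place acts through $\chi\oplus\chi^{-1}$.

(iii) If $\Lambda(z,y)\ne0$, then $f_{z,r}(y)$ is uniformly distributed. This gives the mean.

Consider a pair $y,y'$. If $\Lambda(z,y)$ and $\Lambda(z,y')$ are linearly independent over $\FF_p$, then $(f_{z,r}(y),f_{z,r}(y'))$ is uniformly distributed in $\FF^2$, and the pair contributes $0$. Otherwise $y'=\gamma y+b$ with $\gamma\in\FF_p^*$ and $\Lambda(z,b)=0$. By (\ref{eq:shift}), such a pair contributes
\[
\frac1Q\sum_{s\in\FF}\varepsilon_\chi(s)\,\varepsilon_{\chi'}(\gamma s+\beta),\qquad\beta=f_0(z,b)-\gamma c(z).
\]
For $y'=y$ this is $\delta_{\chi\chi'}+O(Q^{-1})$. For each of the $O(Q)$ other pairs, $\beta\ne0$ by (\ref{eq:good}). Then $s\mapsto\gamma s+\beta$ does not preserve $\{\pm2\}$. The two irreducible self-dual sheaves have different singular sets, so the contribution is $O(Q^{-1/2})$.
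\proofend

For $h\in\cP(k)$, we write $V_{h,\chi}$ for $V_{f_h,\chi}$. It is lisse on the open set $X_h\subset X$ where $f_h$ remains separable of degree $p^{m+1}$. Let $\iota:X_h\to\PP^1$ be the inclusion.

\begin{lem}\label{lem:general}
For all $h$ in a dense open subset of $\cP$, the following hold.
\begin{enumerate}
\item[(i)] Each $V_{h,\chi}$ is irreducible over $k(x)$.
\item[(ii)] $J_{f_h}(k(x))$ has no $\ell$-torsion.
\item[(iii)] Each $H^1(\PP^1,\iota_*V_{h,\chi})$ has odd dimension.
\end{enumerate}
\end{lem}

\proof
First consider $f=f_0+r_0\Lambda+r_1\Lambda^p$ over $k(x,r_0,r_1)$. By Lemma~\ref{lem:sums} and (M1), $V_{f,\chi}$ is irreducible over this field.

We show that $J_f$ has no $\ell$-torsion even over $\kappa(r_0)$, where $\kappa=\overline{k(x,r_1)}$. The function field of $C_f$ is $\kappa(v,y)$, since
\[
r_0=\frac{T_n(v)-f_0-r_1\Lambda^p}{\Lambda}.
\]
Let $\varphi\in\kappa(v,y)^*$ have divisor divisible by $\ell$ on $C_f$. An irreducible factor of $\varphi$ in $\kappa[v,y]$ with multiplicity prime to $\ell$ must lie in a fiber of $r_0$. For $e\in\kappa$, the polynomial $(r_0-e)\Lambda$ is irreducible, because it is the difference of polynomials in $v$ and in $y$ of coprime degrees. Hence, modulo $\kappa(r_0)^*$ and $\ell$-th powers,
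\[
\varphi=\prod_{\Lambda(b)=0}(y-b)^{e_b}.
\]
Since $f_0(b)\ne\pm2$, the function $y-b$ has simple zeros on $C_f$. So $\ell$ divides every $e_b$, as required.

The geometric monodromy group of $T_\ell J_f$ is a compact $\ell$-adic Lie group, so its Frattini subgroup is open \cite[\S 10.6]{serre}. This subgroup defines an irreducible finite \'etale cover of an open subset of $X\times\Af^2$. Apply Bertini's theorem \cite[Th\'eor\`eme 6.3]{jouanolou} to the sections $r_1=h_1(x)$ and then $r_0=h_0(x)$. The cover remains irreducible over the graph of a general $h$. Thus the monodromy group does not drop, which proves (i) and (ii).

For (iii), put $f=f_h$, and let $B\subset X\times\Af^1$ be the curve $f^2=4$. Modulo $2$ we have
\[
\dim H^1(\PP^1,\iota_*V_{h,\chi})\equiv e_c(X_h,V_{h,\chi})\equiv e_c(X\times\Af^1,f^*\cE_\chi)\equiv e_c(B).
\]
The first congruence uses (i) and Corollary~\ref{cor:even}. The second uses Lemma~\ref{lem:sums} (i), and the third uses (M3).

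By (\ref{eq:good}), $B$ does not meet $\Lambda=0$. At a point with $\Lambda\ne0$, the $1$-jet of $f$ can be prescribed freely by varying $h$. So $B$ is smooth for general $h$, and $e_c(B)$ is congruent to the number of its punctures. These are of three kinds.
\begin{itemize}
\item Over $X$, punctures occur only at zeros of $h_1$. For general $h$ these zeros are simple and $h_0$ does not vanish there. The Newton polygon gives exactly one puncture for each of $f=2$ and $f=-2$.
\item At $x=\infty$, the polynomials $(f\mp2)/h_1$ reduce to $\Lambda^p+e\Lambda$ with $e\ne0$, which is separable. So there are $2p^{m+1}$ punctures.
\item Over $\Af^1\setminus X$, the number of punctures is odd by (\ref{eq:odd}).
\end{itemize}
The total is odd.
\proofend

Let $\cP^\circ\subset\cP$ be a dense open set on which Lemma~\ref{lem:general} holds and on which the groups
\[
H^2_c(X_h\times\Af^1,f_h^*\cE_\chi)(1)=H^1_c(X_h,V_{h,\chi})(1)
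\]
form a lisse sheaf. Let $\cH_\chi$ be the quotient of weight $0$ of this sheaf. By \cite{deligne}, its stalks are $H^1(\PP^1,\iota_*V_{h,\chi})(1)$. For $h\in\cP^\circ(\FF)$, the $L$-function over $\FF(x)$ is
\begin{equation}\label{eq:L}
L(s,V_{h,\chi})=\det\bigl(1-Q^{1-s}{\rm Frob}_h\mid\cH_\chi\bigr).
\end{equation}

\begin{prop}\label{prop:mono}
If $d$ is large, the identity component of the geometric monodromy group of $\bigoplus_\chi\cH_\chi$ is $\prod_\chi SO(\cH_\chi)$.
\end{prop}

\proof
For $h\in\cP(\FF)$, put
\[
\tau_\chi(h)=\frac1Q\sum_{z\in X(\FF)}g_\chi(z,h(z)).
\]
By the trace formula and Lemma~\ref{lem:sums} (i), (ii), the Frobenius trace of $\cH_\chi$ at $h\in\cP^\circ(\FF)$ is $\tau_\chi(h)+O(Q^{-1/2})$.

The values of $h$ at any $d+1$ distinct points of $X(\FF)$ are independent and uniformly distributed. The variables $Q^{-1/2}g_\chi(z,h(z))$ are bounded and have mean zero. For fixed $z$ their covariance is $\delta_{\chi\chi'}+O(Q^{-1/2})$.

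Expand a product of at most $d+1$ of the $\tau_\chi$ and take the mean. Terms in which some $z$ occurs exactly once vanish. Among the others, only those in which every $z$ occurs exactly twice survive as $Q\to\infty$. So the joint moments of order at most $d+1$ tend to those of independent standard real Gaussian variables.

The complement of $\cP^\circ(\FF)$ has density $O(Q^{-1})$. By the Cauchy-Schwarz inequality, the moments of order at most $(d+1)/2$ have the same limits on $\cP^\circ(\FF)$. Let $G$ be the geometric monodromy group. By (M1),
\[
\dim(\cH_\chi^{\otimes2j})^G=1\cdot3\cdots(2j-1)\qquad(4j\le d+1),
\]
\[
\dim(\cH_\chi^{\otimes2}\otimes\cH_{\chi'}^{\otimes2})^G=1\qquad(\chi\ne\chi').
\]
Since $\tau_\chi$ is real, we also get $\dim\operatorname{End}_G(\cH_\chi)=1$.

Thus $\cH_\chi$ is irreducible and self-dual. Its rank is odd, so it is orthogonal. The first formula forces the rank to be at least $9$ when $d$ is large. By (M2), the image of $G$ contains $SO(\cH_\chi)$.

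Suppose that the Lie algebra of $G$ did not surject onto $\mathfrak{so}(\cH_\chi)\times\mathfrak{so}(\cH_{\chi'})$ for some $\chi\ne\chi'$. Its image would be the graph of a $G$-equivariant isomorphism $\bigwedge^2\cH_\chi\cong\bigwedge^2\cH_{\chi'}$, which contradicts the second formula. Finally, a subalgebra of a product of simple Lie algebras which surjects onto every pair of factors is the whole product.
\proofend

\medskip
\textsl{Proof of Theorem~\ref{thm:split}.} Fix $d$ as in Proposition~\ref{prop:mono}.

\medskip
\textbf{The family of surfaces.} Over the algebraic closure of $k(\cP)$, let $Z'$ be the smooth affine surface $T_n(v)=f_h$, $x\in X_h$. Choose a smooth projective completion $Z$ of $Z'$ on which $x$ is a morphism. By Proposition~\ref{prop:unram} and (B1), $\alpha$ gives an element of $\Br(Z)$ killed by $n$. Lift it to $\beta\in H^2(Z,\mu_n)$.

Spread out these data, enlarging $\FF_q$ if necessary. We obtain a smooth geometrically connected $\FF_q$-variety $\cU$, dominant and generically finite over $\cP^\circ$, and a smooth projective family $\pi:\cZ\to\cU$ of surfaces $Z_{f_h}$. We may arrange that
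\begin{itemize}
\item the components of $Z\setminus Z'$ extend to relative divisors with geometrically irreducible fibers, and
\item $\beta$ extends to a global section of $R^2\pi_*\mu_n$, whose value on every geometric fiber maps to the pullback of $\alpha$.
\end{itemize}

Let $\cN\subset R^2\pi_*\QQ_\ell(1)$ be spanned by these relative divisors. On each surface, $\cN$ is spanned by the section at infinity and the components of the fibers of $x$, so it is non-degenerate. Put $\cH=\cN^\perp$. Its stalks are the images of $H^2_c(Z',\QQ_\ell(1))$, that is, the quotients of weight $0$ of these groups. By (\ref{eq:dec}),
\[
\cH\otimes\Qb=\bigoplus_{\chi\in\Xi}\cH_\chi .
\]
Passing from $\cP^\circ$ to $\cU$ does not change the identity component of the geometric monodromy group. The summands are irreducible, self-dual and pairwise non-isomorphic, so the sum is orthogonal.

\medskip
\textbf{Lifting $\beta$.} Let $Z_f$ be a closed geometric fiber of $\pi$. The fibration $Z_f\to\PP^1$ has a section, so the torsion of $\Pic(Z_f)$ injects into $J_f(k(x))$. By Lemma~\ref{lem:general} (ii), $H^1(Z_f,\mu_\ell)=0$. By Poincar\'e duality $H^3(Z_f,\mu_\ell)=0$, and hence $H^3(Z_f,\ZZ_\ell(1))=0$. The same then holds for $Z$.

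Thus the image of $\beta$ in $H^2(Z,\QQ_\ell/\ZZ_\ell(1))$ lifts to $H^2(Z,\QQ_\ell(1))$. Write this space as $N\oplus H$, where $N$ and $H$ are the stalks of $\cN$ and $\cH$. Let $U\subset H$ be the projection of the set of all lifts. It is non-empty and open.

\medskip
\textbf{Choice of a fiber.} Apply Lemma~\ref{lem:density} to $U$, taking for $\Gamma$ and $\Gamma'$ the images of the geometric and arithmetic fundamental groups of $\cU$. Its hypotheses hold by Lemma~\ref{lem:general} (iii) and Proposition~\ref{prop:mono}.

By the Chebotarev density theorem, some closed point of $\cU$ has a Frobenius element in the resulting open subset of $\Gamma'$. Let $\FF$ be its residue field and let $f\in\FF(x)[y]$ be the corresponding polynomial. We identify the cohomology of $Z_f$ with that of $Z$ along the path defining this Frobenius element. Then
\begin{enumerate}
\item[(a)] Frobenius fixes a vector $u\in U$, and
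\item[(b)] $1$ is a simple eigenvalue of Frobenius on every $\cH_\chi$.
\end{enumerate}

\medskip
\textbf{Algebraicity of $u$.} By (b) and (\ref{eq:L}), each $L(s,V_{f,\chi})$ has a simple zero at $s=1$. By Lemma~\ref{lem:general} (i) and Proposition~\ref{prop:heegner},
\[
\operatorname{rank}J_f(\FF(x))\ge\#\Xi .
\]
Since $H^1(Z_f,\mu_\ell)=0$, the Jacobian $J_f$ has no constant part. By the Shioda-Tate theorem \cite{shioda}, divisor classes therefore embed $J_f(\FF(x))\otimes\QQ_\ell$ in $H^2(Z_f,\QQ_\ell(1))/N\cong H$.

The image is fixed by Frobenius. By (b), the fixed subspace of $H$ has dimension $\#\Xi$, so it equals the image. In particular $u\in\NS(Z_f)\otimes\QQ_\ell$.

By the definition of $U$, the image of $\beta$ in $H^2(Z_f,\QQ_\ell/\ZZ_\ell(1))$ has a lift in $u+N\subset\NS(Z_f)\otimes\QQ_\ell$. The Kummer sequence shows that its image in $\Br(Z_f)$ is zero. That image is the pullback of $\alpha$.
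\proofend

\section{Proof of Theorem~\ref{thm:cyclic}}

Let $K=k(x,y)$, and let $\alpha\in\Br(K)$ be killed by $n$. Write $n=\prod n_\ell$ as a product of prime powers, and let $\alpha=\sum\alpha_\ell$ be the primary decomposition.

By Theorem~\ref{thm:split} and Lemma~\ref{lem:rs}, each $\alpha_\ell$ is a symbol of degree $n_\ell$. So it is split by a cyclic extension of degree dividing $n_\ell$. The compositum of these extensions is cyclic of degree dividing $n$, and it splits $\alpha$. As $\mu_n\subset K$, the class $\alpha$ is a symbol of degree $n$.

The class of a central division algebra of degree $n$ is killed by $n$. The algebra is therefore Brauer equivalent to a symbol algebra of the same degree. The two are then isomorphic, so the division algebra is cyclic. This proves Theorem~\ref{thm:cyclic}.

Corollary~\ref{cor:prime} follows, because quaternion algebras are cyclic.
\proofend

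\begin{thebibliography}{99}

\bibitem{am} M. Artin and D. Mumford: Some elementary examples of unirational varieties which are not rational, Proc. London Math. Soc. \textbf{25} (1972), 75--95.

\bibitem{abgv} A. Auel, E. Brussel, S. Garibaldi and U. Vishne: Open problems on central simple algebras, Transform. Groups \textbf{16} (2011), 219--264; arXiv:1006.3304.

\bibitem{bvdb} P. Belmans and M. Van den Bergh: Division algebras of degree 5 are cyclic, arXiv:2612.05994.

\bibitem{benoist} O. Benoist: The period-index problem for real surfaces, Publ. Math. IH\'ES \textbf{130} (2019), 63--110.

\bibitem{deligne} P. Deligne: La conjecture de Weil II, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem{dl} P. Deligne and G. Lusztig: Representations of reductive groups over finite fields, Ann. of Math. \textbf{103} (1976), 103--161.

\bibitem{ford} T. J. Ford: Division algebras that ramify only along a singular plane cubic curve, New York J. Math. \textbf{1} (1995), 178--183.

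\bibitem{gt} R. M. Guralnick and P. H. Tiep: Decompositions of small tensor powers and Larsen's conjecture, Represent. Theory \textbf{9} (2005), 138--208.

\bibitem{dj} A. J. de Jong: The period-index problem for the Brauer group of an algebraic surface, Duke Math. J. \textbf{123} (2004), 71--94.

\bibitem{jouanolou} J.-P. Jouanolou: \textit{Th\'eor\`emes de Bertini et applications}, Progr. Math. \textbf{42}, Birkh\"auser, 1983.

\bibitem{katz-gkm} N. M. Katz: \textit{Gauss sums, Kloosterman sums, and monodromy groups}, Ann. of Math. Stud. \textbf{116}, Princeton Univ. Press, 1988.

\bibitem{katz-mmp} N. M. Katz: \textit{Moments, monodromy, and perversity}, Ann. of Math. Stud. \textbf{159}, Princeton Univ. Press, 2005.

\bibitem{mt} P. Mammone and J.-P. Tignol: Dihedral algebras are cyclic, Proc. Amer. Math. Soc. \textbf{101} (1987), 217--218.

\bibitem{mr} B. Mazur and K. Rubin: Finding large Selmer rank via an arithmetic theory of local constants, Ann. of Math. \textbf{166} (2007), 579--612.

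\bibitem{pu} R. Pries and D. Ulmer: Arithmetic of abelian varieties in Artin-Schreier extensions, Trans. Amer. Math. Soc. \textbf{368} (2016), 8553--8595.

\bibitem{qiu} C. Qiu: The Gross-Zagier-Zhang formula over function fields, Math. Ann. \textbf{384} (2022), 625--731; numbering as in arXiv:1903.02092.

\bibitem{rs} L. H. Rowen and D. J. Saltman: Dihedral algebras are cyclic, Proc. Amer. Math. Soc. \textbf{84} (1982), 162--164.

\bibitem{saltman} D. J. Saltman: Cyclic algebras over $p$-adic curves, J. Algebra \textbf{314} (2007), 817--843.

\bibitem{serre} J.-P. Serre: \textit{Lectures on the Mordell-Weil theorem}, Vieweg, 1989.

\bibitem{shioda} T. Shioda: Mordell-Weil lattices for higher genus fibration over a curve, in \textit{New trends in algebraic geometry}, London Math. Soc. Lecture Note Ser. \textbf{264} (1999), 359--373.

\bibitem{zarhin} Yu. G. Zarhin: Endomorphisms of Abelian varieties over fields of finite characteristic, Math. USSR Izv. \textbf{9} (1975), 255--260.

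\end{thebibliography}

\end{document}
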